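\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\hX}{\hat{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title[Canonical desingularization of symplectic varieties]
{The canonical desingularization and the stringy E-function of a symplectic variety}
\author{Claude}
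\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symplectic variety of dimension $2n$. We construct a canonical orbifold desingularization of $X$ with one exceptional divisor for each singular leaf. On it, the symplectic form extends without degeneration to a natural modification of the tangent bundle. We deduce a formula for the stringy E-function of $X$ and prove that $2^nn!\,e_{st}(X)$ is an integer. Hence Batyrev's boundedness conjecture holds for symplectic varieties.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a symplectic variety of dimension $2n$ in the sense of Beauville \cite{Be}, with symplectic form $\sigma$. Examples include moduli spaces of Higgs bundles, character varieties, quiver varieties, normalized nilpotent orbit closures and finite symplectic quotients. The variety $X$ is a finite union of symplectic leaves \cite{Ka}. We call a leaf $S$ \emph{singular} if it lies in $\Sing X$, and we write $c_S$ for its codimension.

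O'Grady \cite{OG} asked, for moduli spaces of sheaves, whether there is a desingularization on which $\sigma$ remains nondegenerate. The answer is usually negative \cite{KLS,BS}. For the moduli space $\bM$ of rank 2 Higgs bundles with trivial determinant, Kiem and Yoo \cite{KY} studied the question through the denominators of the stringy E-function $E_{st}(\bM)$. Their tool is Kirwan's desingularization \cite{Ki}, which requires a presentation as a GIT quotient.

We show that every symplectic variety has an intrinsic desingularization of this kind. On it, O'Grady's question has a positive answer once the cotangent bundle is modified along the exceptional divisors.

\begin{theorem} (Theorems \ref{main} and \ref{wedge}.)
There are a smooth Deligne-Mumford stack $\hX$ and a proper morphism $\pi:\hX\to X$, canonically attached to $X$, with the following properties.
\begin{enumerate}
\item $\pi$ is an isomorphism over $X_{reg}$. The inverse image of $\Sing X$ is a normal crossing divisor with exactly one component $D_S$ for each singular leaf $S$. Each $D_S$ is smooth and proper over an orbifold desingularization $Z_S$ of $\overline S$.
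\item $K_{\hX}=\pi^*K_X+\sum_S(c_S-1)D_S$.
\item The sheaf $\cW$ of $1$-forms on $\hX$ which vanish on the fibers of all the maps $D_S\to Z_S$ is locally free, and $\pi^*\sigma$ is an everywhere nondegenerate section of $\wedge^2\cW$.
\end{enumerate}
\end{theorem}

The morphism $\pi$ is a composition of at most $n$ weighted blow-ups, and its discrepancies are less than $2n$. These bounds are uniform, although the symplectic singularities of a given dimension form an unbounded family.

Batyrev \cite[Conjecture 5.9]{Ba1} conjectured that, for Gorenstein canonical singularities, the denominator of the stringy Euler number $e_{st}$ is bounded in terms of the dimension. Dais and Roczen \cite{DR} disproved this in dimension 3 and asked for which varieties it is true. We prove it for all symplectic varieties.

\begin{theorem} (Corollary \ref{bound} and Propositions \ref{sharp} and \ref{converse}.)
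\begin{enumerate}
\item $E_{st}(X;u,v)\cdot\prod_{k=1}^n\frac{(uv)^{2k}-1}{uv-1}$ lies in $\zz[u,v]$. In particular, $2^nn!\,e_{st}(X)\in\zz$.
\item For every odd $d\ge5$, the resulting bound on the order of the pole at a primitive $d$-th root of unity is sharp.
\item A crepant proper birational morphism $Y\to X$ from a normal variety is a symplectic desingularization if and only if $E(Y)=E_{st}(X)$.
\end{enumerate}
\end{theorem}

We rely on two recent preprints, which extend work of Namikawa and Odaka \cite{NO}. Xu and Zhuang \cite{XZ2} proved that a symplectic singularity is a cone, graded by the valuation of smallest normalized volume. Odaka \cite{Od} proved that this cone is hyperk\"ahler. The weights of the grading are a priori real numbers, and our first step is to show that they are integers. For an isolated singularity this comes from the classical $SU(2)$-action on a hyperk\"ahler cone \cite{Sw}. The periodicity of the grading was proved in \cite{NO} under additional hypotheses and was conjectured there in general; the difficulty is that the metric is incomplete. Our second step is to glue the gradings along a leaf into a weighted center, and to show that blowing up such centers can be iterated.

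Section 2 states the results that we quote. Section 3 proves integrality, Section 4 constructs $\hX$, and Section 5 treats the stringy E-function.

Weighted blow-ups give functorial orbifold resolutions of arbitrary varieties \cite{ATW,Mc}, but those algorithms do not provide a description of the divisors or of their discrepancies. Weighted blow-ups of Poisson varieties are studied in \cite{LMPZ}. The bundle $\cW$ is a holomorphic analogue of the wedge cotangent bundle of a manifold with fibered corners; wedge metrics are used for quiver varieties in \cite{DiR}. We work over $\cc$, and points are closed points.

\section{Preliminaries}

\subsection{Stringy E-function}

We write $E(Z)$ for the Hodge-Deligne polynomial of a variety $Z$, or of the coarse space of a stack $Z$. Put
\[
q=uv,\qquad [c]=\frac{q^c-1}{q-1}.
\]
An \emph{orbifold} is a smooth separated Deligne-Mumford stack of finite type with trivial generic stabilizer.

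Let $X$ have Gorenstein canonical singularities. Let $\pi:Y\to X$ be a proper birational morphism from an orbifold with
\[
K_Y=\pi^*K_X+\sum_{i\in I}(c_i-1)D_i,
\]
where the $D_i$ are smooth divisors with normal crossings. For $J\subset I$, let $D_J^0$ be the locus of points which lie on $D_i$ exactly for $i\in J$. If $Y$ is a variety, Batyrev's definition \cite{Ba1} reads
\[
E_{st}(X)=\sum_JE(D_J^0)\prod_{i\in J}[c_i]^{-1}.
\]
Its value at $u=v=1$ is $e_{st}(X)$.

In general, let $F$ be a connected component of the inertia stack of $Y$, and let $(y,\gamma)\in F$. Suppose $\gamma$ has eigenvalues $\exp(2\pi\sqrt{-1}\alpha_k)$ on $T_yY$ and acts by $\exp(2\pi\sqrt{-1}\beta_i)$ on the fiber of $\cO(D_i)$, where $\alpha_k,\beta_i\in[0,1)$. Put
\begin{equation}\label{weight}
w(F)=\sum_k\alpha_k+\sum_i(c_i-1)\beta_i.
\end{equation}
This is a nonnegative integer because $\gamma$ acts trivially on $\pi^*K_X$. Let $F_J^0$ be the part of $F$ over $D_J^0$. The following formula is due to Batyrev \cite{Ba2} for global quotients, and comes from Yasuda's work \cite{Ya} in general.

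\begin{proposition}\label{orb}
$\displaystyle E_{st}(X)=\sum_F\sum_{J\subset I}q^{w(F)}E(F_J^0)\prod_{i\in J}[c_i]^{-1}$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.3]{Ya}, $E_{st}(X)$ is the integral of $q^{\mathfrak s-\mathrm{ord}\,K_{Y/X}}$ over the twisted arcs of $Y$, where $\mathfrak s$ is the shift number. Index the sectors so that $\mathfrak s=\sum\alpha_k$ on $F$, and choose eigencoordinates adapted to the $D_i$. A coordinate which defines no $D_i$ contributes $q^{\alpha_k}$. A coordinate defining $D_i$ has order $m-\beta_i$ with $m\ge1$, and the arcs with given $m$ have relative measure $(q-1)q^{-m}$. So it contributes
\[
q^{\beta_i}\sum_{m\ge1}(q-1)q^{-m}q^{-(c_i-1)(m-\beta_i)}=q^{c_i\beta_i}[c_i]^{-1}.
\qedhere
\]
\end{proof}

\subsection{The canonical valuation}

Let $y\in Y$ be a log terminal singularity of dimension $d$. For a valuation $v$ centered at $y$, let $A(v)$ be its log discrepancy and $\vol(v)$ its volume. Li's normalized volume $A(v)^d\vol(v)$ \cite{Li} has a minimizer, which is quasi-monomial and unique up to scaling \cite{Bl,Xu,XZ1}. We denote by $v_y$ the minimizer with $A(v_y)=d$ and call it the \emph{canonical valuation}.

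A valuation with $A(v)<\infty$ extends uniquely to the completed local ring, with the same log discrepancy and volume \cite[\S5]{JM}. Hence $v_y$ is compatible with \'etale morphisms.

\begin{lemma}\label{product}
The canonical valuation of $\bA^1\times Y$ at $(0,y)$ is
\[
\sum f_it^i\mapsto\min_i\,(v_y(f_i)+i).
\]
\end{lemma}

\begin{proof}
Call the canonical valuation $v$. By uniqueness it is invariant under rescaling $t$. So $v(\sum f_it^i)=\min(v'(f_i)+ib)$, where $v'$ is its restriction to $Y$ and $b=v(t)$. For a valuation of this form, $A(v)=A(v')+b$ and $\vol(v)=\vol(v')/b$. The function $(A(v')+b)^{d+1}\vol(v')/b$ is smallest precisely when $b=A(v')/d$ and $v'$ is a minimizer. Since $A(v)=d+1$, we get $b=1$ and $v'=v_y$.
\end{proof}

\subsection{Symplectic varieties}

A normal variety is \emph{symplectic} if its smooth locus has a symplectic form which extends to a regular form on a resolution. By \cite{Na}, the extension condition is equivalent to having canonical singularities.

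The \emph{strata} of a reduced scheme $Y$ of finite type are the connected components of the smooth loci of $Y$, $\Sing Y$, $\Sing\Sing Y,\dots$. The strata of a symplectic variety are its symplectic leaves \cite{Ka}.

We use the following results of Xu-Zhuang and Odaka.

\begin{theorem}\label{input} (\cite{XZ2,Od})
The germ of a symplectic variety at a singular point is analytically isomorphic to the germ of an affine symplectic variety $C=\Spec R$ at its vertex $o$. Here $R=\bigoplus_{\lambda\ge0}R_\lambda$ is graded by real numbers, $R_0=\cc$, and the following hold.
\begin{enumerate}
\item The symplectic form has weight $2$, and $v_o(f)$ is the lowest weight occurring in $f$.
\item A nonzero homogeneous $p$-form on $U=C_{reg}$ has weight at least $p$.
\item $U$ has a hyperk\"ahler cone metric $(g,I,J,K)$ with radius $r$, where $I$ is the given complex structure. The K\"ahler form of $I$ is a constant multiple of $dd^cr^2$. The vector field $\nu=r\nabla r$ satisfies $\nabla\nu=\mathrm{id}$, and $\nu f=\lambda f$ for $f\in R_\lambda$.
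\item $r^2$ extends to a locally bounded plurisubharmonic function on $C$. For $0<a<b$, the set $U_{a,b}=\{a\le r\le b\}\subset U$ is relatively compact in $C-\{o\}$.
\item Let $h=(h_1,\dots,h_N)$ generate the ideal of $\Sing C$. On each $U_{a,b}$ we have $|\nabla h|_g\le L|h|^{-L}$ for some $L>0$.
\end{enumerate}
\end{theorem}

Items (1) and (3) are \cite[Theorem 1.2 and Corollary 1.3]{Od}, together with the fact that the grading of a K-semistable cone minimizes the normalized volume \cite{LX}. Item (2) is \cite[Theorem 1.6(2)]{XZ2}, and item (4) is \cite[Lemma 2.1]{Od}.

Item (5) follows from the metric estimate in \cite[\S2.3]{Od}, which builds on \cite{Ng}. On a log resolution, over $U_{a,b}$, the metric $g$ dominates a fixed Hermitian metric times a power of the norm of an equation of the exceptional divisor. That norm is at least a constant times $|h|$, because $h$ vanishes on the divisor.

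\section{Symplectic cones}

In this section $C$, $U$ and $h$ are as in Theorem \ref{input}. We put $d=\dim C$ and $\varphi=\log|h|^2$.

\begin{theorem}\label{integral}
If $R_\lambda\ne0$, then $\lambda$ is an integer.
\end{theorem}

The quaternions act on $U$ infinitesimally. We show that certain complex lines in the orbits almost never run into $\Sing C$. Liouville's theorem on these lines then gives the result.

\subsection{An energy estimate}

\begin{lemma}\label{energy}
Let $\varphi_t=\max(\varphi,-t)$. Then $\int_{U_{a,b}}|\nabla\varphi_t|^2=o(t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Take a log resolution of the ideal $(h)$ which is an isomorphism over $U$, and pull everything back to it. Then $dd^c\varphi=[D]+\theta$, where $D$ is an effective divisor over $\Sing C$ and $\theta$ is a smooth semipositive form. Let $T=(dd^cr^2)^{d-1}$ be the Bedford-Taylor product. The current $\varphi T$ has locally finite mass \cite[III, \S4]{De}, so $T$ has no mass on $D$. We claim that
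\begin{equation}\label{noflux}
dd^c(\varphi T)=\theta\wedge T.
\end{equation}

Locally on $C$, the function $r^2$ is a decreasing limit of restrictions $u_m$ of smooth plurisubharmonic functions on an ambient space. Put $T_m=(dd^cu_m)^{d-1}$. Since $\dim\Sing C\le d-2$, the form $T_m$ restricts to zero on $D$. Hence $dd^c(\varphi T_m)=\theta\wedge T_m$. Moreover $T_m\to T$ and $\varphi T_m\to\varphi T$ by \cite[III, \S4]{De}, because the only unbounded potential is $\varphi$ and it is unbounded only along a divisor. This proves \eqref{noflux}.

Choose a smooth convex function $G$ with $G(x)=0$ for $x\le-1$, $G(x)=x$ for $x\ge1$, and $G''>0$ on $(-1,1)$. Put $G_t(x)=G(x+t)-t$. Then $G_t(\varphi)$ is smooth and decreases to $\varphi$. For a test function $\chi\ge0$, integration by parts gives
\[
\int\chi\,G_t''(\varphi)\,d\varphi\wedge d^c\varphi\wedge T
=\int G_t(\varphi)\,dd^c\chi\wedge T-\int\chi\,G_t'(\varphi)\,\theta\wedge T.
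\]
The right side tends to $0$ by dominated convergence and \eqref{noflux}. Take $\chi=1$ over $U_{a,b}$. Then the integral of $|\nabla\varphi|^2$ over $U_{a,b}\cap\{|\varphi+t|\le\frac12\}$ tends to $0$. The lemma follows by adding up these shells.
\end{proof}

\subsection{Quaternionic orbits}

Let $\hh$ act on $TU$ on the left through $I,J,K$. For $a\in\hh$, put $V_a=a\nu$. As $\nabla V_a=a$, we have
\[
[V_a,V_b]=V_{ba-ab},\qquad
\mathcal L_{V_a}g=2\,\mathrm{Re}(a)\,g,\qquad
V_ar=\mathrm{Re}(a)\,r.
\]
The vector fields $z\mapsto az$ on $\hh^*$ have the same brackets. So the fields $(az,V_a)$ span an integrable distribution on $\hh^*\times U$. Its leaf through $(1,x)$ is locally the graph of a germ
\[
e_x:(\hh^*,1)\to(U,x),\qquad de_x(az)=V_a(e_x(z)).
\]
We identify $z=z_1+z_2j\in\hh$ with $(z_1,z_2)\in\cc^2$. Then $e_x$ is holomorphic, multiplies lengths by $r(x)$, and satisfies
\begin{equation}\label{orbit}
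r(e_x(z))=|z|\,r(x),\qquad e_{e_x(z)}(z')=e_x(z'z).
\end{equation}

For $\zeta\in\cc$, let $\Phi_\zeta(x)$ be the value at $1+\zeta j$ of the continuation of $e_x$ along the segment from $1$, when this continuation exists. The map $\Phi_\zeta$ is the time one map of the vector field $V_{a(s)}$, where $a(s)=\zeta j(1+s\zeta j)^{-1}$. So it is a diffeomorphism between open subsets of $U$, and it multiplies $g$ by $1+|\zeta|^2$.

Let $\rho(x)\in(0,\infty]$ be the largest number such that $\Phi_\zeta(x)$ is defined on the whole disc $\Delta_x=\{|\zeta|<\rho(x)\}$. The function $\rho$ is lower semicontinuous. The map $\zeta\mapsto\Phi_\zeta(x)$ has its graph in one leaf of our distribution. Hence it is holomorphic on $\Delta_x$ and multiplies lengths by $r(x)$.

\begin{lemma}\label{complete}
$\rho(x)=\infty$ for almost every $x\in U$.
\end{lemma}

\begin{proof}
Fix $0<a<b$ and $M>0$, and let $B=\{x\in U_{a,b}:\rho(x)\le M\}$. It suffices to show that $B$ has measure zero. For $x\in B$, the disc $\Delta_x$ is mapped into $U'=U_{a,b'}$, where $b'=b\sqrt{1+M^2}$. Let $L$ be the constant of Theorem \ref{input}(5) for $U'$, and put $\alpha=2/(L+1)$.

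Let $x\in B$ and $\psi(\zeta)=\varphi(\Phi_\zeta(x))$. By the maximality of $\rho(x)$, there is $\zeta_0\in\partial\Delta_x$ such that $\Phi_{\zeta_0}(x)$ is undefined. Then $\Phi_{s\zeta_0}(x)$ leaves every compact subset of $U$ as $s\to1$. By Theorem \ref{input}(4), $|h|$ tends to $0$ along this path. The function $|h|^{L+1}$ has bounded gradient on $U'$, so its pull-back to $\Delta_x$ is Lipschitz. Therefore
\begin{equation}\label{decay}
\psi(\zeta)\le\alpha\log|\zeta-\zeta_0|+O(1)\qquad\text{on }\Delta_x.
\end{equation}
Here and below, $O(1)$ may depend on $x$.

Use polar coordinates $(s,\vartheta)$ centered at $\zeta_0$, with $\vartheta=0$ pointing to the origin. The sector $0<s\le\rho(x)$, $|\vartheta|\le\pi/4$ lies in $\Delta_x$, and $\psi$ is bounded on its outer arc. By \eqref{decay}, $\psi\le-t$ at a radius $s_t$ with $\log s_t=-t/\alpha+O(1)$. Put $\psi_t=\max(\psi,-t)$. For large $t$, the Cauchy-Schwarz inequality on each ray gives
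\[
(t-O(1))^2\le\Big(\int_{s_t}^{\rho(x)}|\partial_s\psi_t|\,ds\Big)^2
\le\Big(\frac t\alpha+O(1)\Big)\int_{s_t}^{\rho(x)}|\partial_s\psi_t|^2s\,ds.
\]
Hence $N_t(x)=\int_{\Delta_x}|\nabla\psi_t|^2$ satisfies
\begin{equation}\label{lower}
\liminf_{t\to\infty}N_t(x)/t\ge\pi\alpha/2.
\end{equation}

On the other hand, each $\Phi_\zeta$ is injective and does not decrease volume. By Fubini's theorem and Lemma \ref{energy},
\[
\int_BN_t\le b^2\pi M^2\int_{U'}|\nabla\varphi_t|^2=o(t).
\]
By Fatou's lemma and \eqref{lower}, $B$ has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
Let $0\ne f\in R_\lambda$ and fix an integer $k>\lambda$. By Theorem \ref{input}(4) and homogeneity, $|f|/r^\lambda$ is bounded on $U$. If $\rho(x)=\infty$, then $f(\Phi_\zeta(x))$ is an entire function of growth $O(|\zeta|^\lambda)$. Thus
\[
\partial_\zeta^k\,f(e_x(1+\zeta j))\big|_{\zeta=0}=0.
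\]
By Lemma \ref{complete} and continuity, this identity holds for every $x\in U$.

Fix $x$ with $f(x)\ne0$, and put $P=f\circ e_x$. Apply the identity at the points $e_x(z)$, using \eqref{orbit} and $jz=(-\bar z_2,\bar z_1)$. We get
\[
(-\bar z_2\partial_{z_1}+\bar z_1\partial_{z_2})^kP=0
\]
near $z=1$. Since $P$ is holomorphic, the coefficient of each monomial in $\bar z_1,\bar z_2$ vanishes. So all $k$-th partial derivatives of $P$ vanish, and $P$ is a nonzero polynomial. It satisfies $(z_1\partial_{z_1}+z_2\partial_{z_2})P=\lambda P$, and hence $\lambda\in\zz$.
\end{proof}

\subsection{Charts}

\begin{definition}
A \emph{slice} is an affine symplectic variety $C=\Spec R$, graded by nonnegative integers with $R_0=\cc$, which satisfies (1) and (2) of Theorem \ref{input} and whose vertex is a leaf. A point also counts as a slice.

A \emph{chart} of a Deligne-Mumford stack $Y$ at a point $y$ is a pointed scheme $W$ with \'etale morphisms to $(Y,y)$ and to $(\bA^k\times C,(0,o))$, where $C$ is a slice. The integer $k$ may be odd.
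\end{definition}

\begin{corollary}\label{charts}
A symplectic variety has a chart at every point.
\end{corollary}

\begin{proof}
This is clear at smooth points. At a singular point, Theorems \ref{input} and \ref{integral} and Artin approximation \cite[Corollary 2.6]{Ar} reduce us to the vertex of an integrally graded cone $\Spec R$ as above.

The Poisson bracket has degree $-2$. If $\{R_1,R_1\}=0$, all brackets vanish at $o$, so $\{o\}$ is a leaf. Otherwise choose $x_1,x_2\in R_1$ with $\{x_1,x_2\}=1$. The derivations $\{x_i,-\}$ commute, and they are locally nilpotent because they have degree $-1$. Hence $R=\cc[x_1,x_2]\otimes R'$ as graded Poisson algebras, where $R'$ is their common kernel.

The variety $\Spec R'$ is symplectic. It satisfies (1) by Lemma \ref{product}, and (2) by pulling forms back to $\Spec R$. We conclude by induction on the dimension.
\end{proof}

\section{The canonical desingularization}

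Let $Y$ be an irreducible Deligne-Mumford stack of finite type with a chart at every point. Let $c(y)$ be the codimension of the stratum through $y$, computed on an \'etale atlas. Then $c(y)=\dim C$ for any chart at $y$.

The leaves of a slice are $\cc^*$-invariant, so $\{o\}$ is its only leaf of dimension $0$. It follows that $c(y)$ is upper semicontinuous, and that its level set for the value $c$ is smooth of codimension $c$.

Suppose $c>0$ is the largest value, and let $Z\subset Y$ be the closed substack where it is attained. For an \'etale morphism $W\to Y$ from a scheme and $m\in\zz$, put
\[
\cI_m(W)=\{f\in\cO(W): v_y(f)\ge m\text{ for all }y\in W\text{ over }Z\}.
\]
These are sheaves of ideals, because $v_y$ is compatible with \'etale morphisms. They involve no choices.

\begin{lemma}\label{glue}
If $W\to\bA^k\times\Spec R$ is a chart at a point of $Z$, then $\cI_m|_W=R_{\ge m}\cO_W$. In particular $\cI_m$ is coherent.
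\end{lemma}

\begin{proof}
The part $Z_W$ of $W$ over $Z$ is the inverse image of $\bA^k\times\{o\}$. Let $y\in Z_W$. By Lemma \ref{product}, $v_y$ gives weight $1$ to linear coordinates on $\bA^k$ centered at $y$, and weight $i$ to $R_i$. Hence $R_{\ge m}\cO_W\subset\cI_m$.

Conversely, suppose a local section $f$ lies in $R_{\ge i}\cO_W$ but not in $R_{\ge i+1}\cO_W$, for some $i<m$. By flatness, the quotient of these ideals is $\cO_{Z_W}\otimes R_i$. The class of $f$ is nonzero at some point $y\in Z_W$, and there $v_y(f)=i<m$.
\end{proof}

We can now form the weighted blow-up (compare \cite{ATW})
\[
\Bl Y=\Big[\Big(\Spec_Y\bigoplus_{m\in\zz}\cI_mt^{-m}-V\Big)\Big/\cc^*\Big],
\]
where $V$ is the common zero locus of the $\cI_mt^{-m}$ with $m>0$. For a slice $C=\Spec R$, the algebra $\bigoplus R_{\ge m}t^{-m}$ is isomorphic to $R[t]$. Thus
\begin{equation}\label{model}
\Bl C=[((C-\{o\})\times\bA^1)/\cc^*]\longrightarrow C,\qquad(y,t)\mapsto t\cdot y,
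\end{equation}
where $\cc^*$ acts with weight $-1$ on $\bA^1$.

By Lemma \ref{glue}, over a chart at a point of $Z$, the morphism $\Bl Y\to Y$ is the pull-back of $\bA^k\times\Bl C\to\bA^k\times C$. So it is proper, it is an isomorphism outside $Z$, and its exceptional divisor is $\{t=0\}$.

The stack $\Bl Y$ need not be symplectic, but it still has charts.

\begin{lemma}\label{step}
At each point of its exceptional divisor, $\Bl C$ has a chart to $\bA^1\times\bA^{l-1}\times C'$ with $\dim C'<\dim C$, in which the exceptional divisor is defined by the first coordinate.
\end{lemma}

\begin{proof}
Represent the point by $(y,0)$ with $y\ne o$. Choose a homogeneous function $f$ of positive weight with $f(y)=1$, and let $\Sigma=\{f=1\}\subset C$. Then $\bA^1\times\Sigma\to\Bl C$ is \'etale, and the exceptional divisor pulls back to $\{0\}\times\Sigma$.

By Corollary \ref{charts}, $C$ has a chart $W\to\bA^l\times C'$ at $y$. Near $y$, the fiber of the smooth morphism $W\to C'$ over the vertex is \'etale over the leaf through $y$. That leaf contains $\cc^*y$, so $df$ is nonzero on it at $y$. Thus $l\ge1$. After shrinking $W$, we may therefore replace one of the coordinates of $\bA^l$ by $f-1$ and still have an \'etale morphism. Its restriction to $\{f=1\}$ is a chart of $\Sigma$ with target $\bA^{l-1}\times C'$.
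\end{proof}

Now let $X$ be a symplectic variety of dimension $2n$. Slices have even dimension, so we obtain a tower
\[
\hX=Y_0\to Y_2\to\cdots\to Y_{2n-2}\to Y_{2n}=X
\]
in which $c(y)\le c$ on $Y_c$. Here $Y_{c-2}\to Y_c$ is the weighted blow-up along $Z_c=\{y\in Y_c:c(y)=c\}$, or the identity if $Z_c$ is empty. We write $D_c$ for its exceptional divisor and for the pull-backs of this divisor to the later stages, and $p_c:D_c\to Z_c$ for the projection. We call $\pi:\hX\to X$ the \emph{canonical desingularization}.

\begin{theorem}\label{main}
\begin{enumerate}
\item $\hX$ is an orbifold, and $\pi$ is proper and an isomorphism over $X_{reg}$. The construction is independent of $\sigma$ and commutes with smooth base change.
\item The connected components $Z_S$ of $Z_c$ and $D_S$ of $D_c\subset\hX$ are indexed by the leaves $S$ of codimension $c$. Each $Z_S$ is an orbifold, proper and birational over $\overline S$, and $D_S\to Z_S$ is smooth and proper.
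\item $\pi^{-1}(\Sing X)=\bigcup D_S$ has normal crossings. If $D_S$ meets $D_{S'}$, then one of $S,S'$ lies in the closure of the other.
\item $K_{\hX}=\pi^*K_X+\sum_S(c_S-1)D_S$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the following by descending induction on $c$. Every point $y\in Y_c$ has a chart to $\bA^k\times C$ with $\dim C\le c$ such that, for each $e>c$ with $y\in D_e$, there are a coordinate $t_e$ of $\bA^k$ and a set $B_e$ of $2n-e$ other coordinates satisfying:
\begin{enumerate}
\item[(a)] $D_e=\{t_e=0\}$, and the $t_e$ are distinct;
\item[(b)] the image of $p_e^*\Omega_{Z_e}\to\Omega_{D_e}$ is generated by the $dx$ with $x\in B_e$;
\item[(c)] $t_{e'}\in B_e$ if and only if $e'>e$.
\end{enumerate}

For $c=2n$ this is Corollary \ref{charts}. In passing from $Y_c$ to $Y_{c-2}$, nothing changes outside $Z_c$. At a point of $Z_c$ we have $\dim C=c$ and $k=2n-c$. Lemmas \ref{glue} and \ref{step} give, at each point above it, a chart to
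\[
\bA^k\times\bA^1\times\bA^{l-1}\times C'.
\]
The old $t_e$ and $B_e$ are pulled back from $\bA^k$ and retain their properties. We take for $t_c$ the coordinate of $\bA^1$, and for $B_c$ all the coordinates of $\bA^k$. This completes the induction.

For $c=0$ the slices are points. So $\hX$ is smooth, and by (a) the $D_c$ are smooth with normal crossings. The maps $p_c$ are smooth by (b). A smooth morphism is \'etale locally a projection with fiber an affine space, so Lemma \ref{glue} shows that the ideals $\cI_m$ commute with smooth pull-back. This proves (1).

The leaves of codimension $c$ are the connected components of the smooth locus $\{x\in X:c(x)=c\}$. This locus is identified with $Z_c-\bigcup_{e>c}D_e$, which is dense in the smooth stack $Z_c$ by (a). Likewise, the complement of the other divisors is dense in $D_c\subset\hX$. By \eqref{model}, it is an \'etale locally trivial bundle over these leaves, with irreducible fibers $[C_{reg}/\cc^*]$. This proves (2).

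Suppose $D_S$ meets $D_{S'}$ with $S\ne S'$. Then $c_S\ne c_{S'}$, say $c_S>c_{S'}$. By (b) and (c), $D_S\cap D_{S'}\to Z_S$ is smooth, and hence dominant. Therefore $S\subset\pi(D_{S'})=\overline{S'}$, which proves (3).

Near a general point of $D_S$, the morphism $\pi$ is \'etale locally the product of $\bA^k$ with
\[
\mu:\bA^1\times\Sigma_{reg}\to C,\qquad(t,y)\mapsto t\cdot y.
\]
Here $\dim C=c_S$, and $\Sigma$ is as in Lemma \ref{step}. Let $\xi$ be the Euler vector field of $C$. A form $\eta$ of weight $m$ on $C_{reg}$ satisfies
\begin{equation}\label{pull}
\mu^*\eta=t^m\,\eta|_\Sigma+t^{m-1}dt\wedge(\iota_\xi\eta)|_\Sigma.
\end{equation}
The symplectic volume form of $C$ has weight $c_S$, and $\xi$ is transverse to $\Sigma$. So its pull-back vanishes to order exactly $c_S-1$ along $t=0$. This proves (4).
\end{proof}

We turn to the symplectic form. Let
\[
\cW=\ker\Big(\Omega_{\hX}\to\bigoplus_S\Omega_{D_S/Z_S}\Big).
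\]

\begin{theorem}\label{wedge}
The sheaf $\cW$ is locally free, and $\pi_*\wedge^p\cW$ is the sheaf $\Omega_X^{[p]}$ of reflexive $p$-forms for every $p$. The form $\pi^*\sigma$ is an everywhere nondegenerate section of $\wedge^2\cW$.
\end{theorem}

\begin{proof}
Take coordinates $x_1,\dots,x_{2n}$ on $\hX$ as in the preceding proof. Let $F_e$ be the set of the $e-1$ coordinates outside $B_e\cup\{t_e\}$. A form $\sum a_idx_i$ lies in $\cW$ if and only if $t_e$ divides $a_i$ whenever $x_i\in F_e$. So $\cW$ has the local basis
\[
\Big(\prod_{e\,:\,x_i\in F_e}t_e\Big)dx_i,\qquad1\le i\le2n.
\]
By Theorem \ref{main}(4), we have an equality of subsheaves of $K_{\hX}$,
\begin{equation}\label{det}
\wedge^{2n}\cW=K_{\hX}\Big(-\sum(c_S-1)D_S\Big)=\pi^*K_X.
\end{equation}

Clearly $\pi_*\wedge^p\cW\subset\Omega^{[p]}_X$. Since $\wedge^p\cW$ is locally free, the reverse inclusion can be checked at a general point of each $D_S$. There $\cW$ is spanned by $\Omega_{\bA^k}$, $dt$ and $t\,\Omega_\Sigma$. The reflexive forms on $\bA^k\times C$ are generated by products of forms on $\bA^k$ with homogeneous forms $\eta$ on $C_{reg}$. If $\eta$ has degree $b$, then its weight is at least $b$ by Theorem \ref{input}(2). So $\mu^*\eta$ is a section of $\wedge^b\cW$ by \eqref{pull}, as required.

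In particular $\pi^*\sigma$ is a section of $\wedge^2\cW$. Its $n$-th power generates $\pi^*K_X$, so it is nondegenerate by \eqref{det}.
\end{proof}

\section{Stringy E-function of $X$}

For a set $J$ of singular leaves, put
\[
P_J=\sum_Fq^{w(F)}E(F_J^0)\in\zz[u,v],
\]
where $F$ runs over the components of the inertia stack of $\hX$. Proposition \ref{orb} and Theorem \ref{main} give the following.

\begin{theorem}\label{formula}
For every symplectic variety $X$,
\[
E_{st}(X)=E(X_{reg})+\sum_{\overline S_1\subsetneq\cdots\subsetneq\overline S_k}
\frac{P_{\{S_1,\dots,S_k\}}}{[c_{S_1}]\cdots[c_{S_k}]},
\]
where the sum is over the nonempty chains of singular leaves.
\end{theorem}

The codimensions in a chain are distinct elements of $\{2,4,\dots,2n\}$. This proves Batyrev's conjecture for $X$.

\begin{corollary}\label{bound}
$[2][4]\cdots[2n]\cdot E_{st}(X)\in\zz[u,v]$, and $2^nn!\,e_{st}(X)\in\zz$.
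\end{corollary}

The polynomial $[2][4]\cdots[2n]$ is the E-polynomial of the flag variety of $Sp(2n)$. For odd $d>1$, it vanishes to order $\lfloor n/d\rfloor$ at a primitive $d$-th root of unity.

\begin{proposition}\label{sharp}
For every $n$ and every odd $d\ge5$, there is a symplectic variety of dimension $2n$ whose stringy E-function has a pole of order $\lfloor n/d\rfloor$ at each primitive $d$-th root of unity $q$.
\end{proposition}

\begin{proof}
Write $d=2k-3$, and let $O$ be the closure of the minimal nilpotent orbit of $\mathfrak{so}(2k)$. It has dimension $2d$ and is the cone over the Grassmannian $Q$ of isotropic planes in $\cc^{2k}$, for which
\[
E(Q)=[k]\,(1+q^{k-2})\,\frac{q^{2k-2}-1}{q^2-1}.
\]
The symplectic form has weight $1$ for the scaling action. So the ordinary blow-up of the vertex is a resolution with discrepancy $d-1$, and $E_{st}(O)=q^dE(Q)/[d]$.

Since $d$ is odd and $k<d<2k-2<2d$, no factor of $E(Q)$ vanishes at a primitive $d$-th root of unity. The variety $O^m\times\bA^{2(n-md)}$ with $m=\lfloor n/d\rfloor$ has the required property.
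\end{proof}

A symplectic desingularization $Y\to X$ satisfies $E(Y)=E_{st}(X)$ \cite{Ba1}. This is the obstruction used in \cite{KY}. The nondegeneracy in Theorem \ref{wedge} gives a converse.

\begin{proposition}\label{converse}
Let $Y\to X$ be a crepant proper birational morphism from a normal variety. If $E(Y)=E_{st}(X)$, then $Y$ is smooth.
\end{proposition}

\begin{proof}
The variety $Y$ is symplectic and $E_{st}(Y)=E_{st}(X)$, so we may assume $Y=X$. Suppose $X$ is singular, and let $S$ be a singular leaf of least codimension $c$. By hypothesis, $E(\Sing X)$ is the sum of the terms with $J\ne\emptyset$ in Proposition \ref{orb}.

Put $u=v$. Every nonzero term has positive leading coefficient, and $E(\Sing X)$ has degree $2(2n-c)$. So it suffices to find one term of larger degree.

Let $C$ be a slice at a point of $S$. Then $C-\{o\}$ is smooth. If $\cc^*$ acted freely on it, the quotient would be a Fano manifold of dimension $c-1$ with canonical bundle $\cO(-c)$. By the Kobayashi-Ochiai theorem it would be a projective space, and $C$ would be smooth. Hence some point $y\in D_S$ over $S$ has an automorphism $\gamma\ne1$. Let $F$ be the component of the inertia stack containing $(y,\gamma)$.

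By \eqref{model}, $\gamma$ acts on the normal line of $D_S$ with an exponent $\beta\in(0,1)$. Replacing $\gamma$ by its inverse if necessary, we may assume $\beta\ge\frac12$. Let $\alpha_1,\dots,\alpha_{c-1}\in[0,1)$ be its exponents along the fiber of $D_S\to Z_S$. On $\cW^*_y$ it has $2n-c$ exponents $0$, together with the exponents
\begin{equation}\label{list}
\beta,\quad\beta+\alpha_1,\quad\dots,\quad\beta+\alpha_{c-1}.
\end{equation}
By \eqref{weight}, the sum of this list is $w(F)$. If $m$ of its entries equal $\beta$, then $\dim F=2n-c+m-1$.

Since $\gamma$ preserves a symplectic form on $\cW^*_y$, the list \eqref{list} splits into $c/2$ pairs with integral sums. A pair has sum at least $2$, unless both of its entries equal $\beta=\frac12$. So every pair contributes at least $2$ to $w(F)+m$, and the pair containing the first entry contributes at least $3$. Thus $w(F)+m>c$. The term indexed by $F$ and $J=\{S\}$ therefore has degree
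\[
2(\dim F+w(F)-c+1)>2(2n-c).
\qedhere
\]
\end{proof}

Finally, consider the moduli space $\bM$ of \cite{KY}, for a curve of genus $g\ge3$. Its singular leaves have codimensions $4g-6$ and $6g-6$. By Theorem \ref{formula}, $[4g-6][6g-6]\,E_{st}(\bM)$ is a polynomial. The third blow-up in Kirwan's desingularization introduces the denominator $1-q^{4g-5}$ into \cite[Theorem 5.2]{KY}, and we expect it to cancel. It does: over a common denominator, the last summand of that formula reduces to
\[
2^{2g}\,\frac{(1-q^{2g-2})(1-q^{2g})}{(1-q^2)(1-q^{2g-3})}.
\]

\begin{thebibliography}{LMPZ}

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, arXiv:1906.07106.

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Ba1]{Ba1} V. Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, arXiv:alg-geom/9711008.

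\bibitem[Ba2]{Ba2} V. Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem[BS]{BS} G. Bellamy and T. Schedler, \emph{Symplectic resolutions of character varieties}, Geom. Topol. 27 (2023).

\bibitem[Bl]{Bl} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).

\bibitem[DR]{DR} D. Dais and M. Roczen, \emph{On the string-theoretic Euler number of 3-dimensional A-D-E singularities}, arXiv:math/0011117.

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DiR]{DiR} P. Dimakis and F. Rochon, \emph{Asymptotic geometry at infinity of quiver varieties}, arXiv:2410.15424.

\bibitem[JM]{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

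\bibitem[Ka]{Ka} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KLS]{KLS} D. Kaledin, M. Lehn and C. Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).

\bibitem[KY]{KY} Y.-H. Kiem and S.-B. Yoo, \emph{The stringy E-function of the moduli space of Higgs bundles with trivial determinant}, arXiv preprint, July 2005.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).

\bibitem[LMPZ]{LMPZ} S. Lapointe, M. Matviichuk, B. Pym and B. Zupancic, \emph{Weighted blowups and 3d Poisson desingularizations}, arXiv:2604.16698.

\bibitem[Li]{Li} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem[LX]{LX} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

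\bibitem[MM]{Mc} M. McQuillan and G. Marzo, \emph{Very fast, very functorial, and very easy resolution of singularities}, arXiv:1906.06745.

\bibitem[Na]{Na} Y. Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

\bibitem[NO]{NO} Y. Namikawa and Y. Odaka, \emph{Canonical torus action on symplectic singularities}, preprint, 2025.

\bibitem[Ng]{Ng} T.-T. Nghiem, \emph{On the regularity of conical Calabi-Yau potentials}, Ann. Polon. Math. 131 (2023).

\bibitem[Od]{Od} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[OG]{OG} K. O'Grady, \emph{Desingularized moduli spaces of sheaves on a K3}, J. Reine Angew. Math. 512 (1999).

\bibitem[Sw]{Sw} A. Swann, \emph{HyperK\"ahler and quaternionic K\"ahler geometry}, Math. Ann. 289 (1991).

\bibitem[Xu]{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

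\bibitem[XZ1]{XZ1} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ2]{XZ2} C. Xu and Z. Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.

\bibitem[Ya]{Ya} T. Yasuda, \emph{Motivic integration over Deligne-Mumford stacks}, Adv. Math. 207 (2006), arXiv:math/0312115.

\end{thebibliography}

\end{document}
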